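\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bN}{\mathbb N}
\newcommand{\bA}{\mathbb A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Div}{Div}

\title{A linear height gap theorem for solvable dynamical sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

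\begin{document}

\begin{abstract}
We consider the sequences of algebraic numbers that can be built from constants by field operations and by solving linear recurrences, nested to any depth. We prove that, on each of finitely many residue classes, such a sequence either is eventually a rational function of $n$, or has logarithmic Weil height at least linear in $n$ for most $n$. The same dichotomy holds along dense orbits of every birational map that is a tower of fibrations of bounded relative degree. For these maps, the lower bound $\log n$ of Bell, Hu, and Satriano is thus replaced by the optimal bound $n$, with rational functions of $n$ as the only exceptions.
\end{abstract}

\maketitle

\section{Introduction}

When a sequence of algebraic numbers is produced by a finite algebraic rule, its height cannot grow at an arbitrary rate, and slow growth tends to have a structural cause. For coefficients of Mahler functions, Adamczewski, Bell, and Smertnig \cite{ABS} made this principle into a complete classification. The possible orders of growth are $n$, $\log^2 n$, $\log n$, $\log\log n$, and $1$. The widest gap in this list lies just below $n$.

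Two other settings have been studied from this point of view. The first is that of \emph{holonomic} sequences, the coefficient sequences of $D$-finite power series. Bell, Nguyen, and Zannier proved that a height in $o(\log n)$ is then bounded \cite{BNZ1}. In \cite{BNZ2} they obtained logarithmic lower bounds on sets of positive upper density, and they asked for a full classification. The expected orders are $1$, $\log n$, $n$, and $n\log n$. Dimitrov \cite{Dim} proved a gap theorem for the joint height of the first $n$ terms, and Kenison et al.\ \cite{KKL} obtained linear lower bounds for certain hypergeometric sequences.

The second setting is that of \emph{dynamical sequences} $f(\Phi^n(x))$, where $\Phi$ is a rational self-map of a variety and $f$ is a rational function. Bell, Ghioca, and Satriano \cite{BGS} conjectured that such a sequence takes finitely many values if its height is in $o(\log n)$. This was proved by Bell, Hu, and Satriano \cite{BHS}.

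In both settings the bound $\log n$ is attained by rational functions of $n$. We show that, in a large class of dynamical sequences, these are the only sequences whose height grows more slowly than $n$.

\subsection{The Linear Gap Theorem}

We write $h$ for the absolute logarithmic Weil height \cite{BG}. As in \cite{ABS}, the notation $a_n\in\Omega(b_n)$ is the negation of $a_n\in o(b_n)$.

\begin{definition}
The set of \emph{nested sequences} is the smallest set of $\Qbar$-valued sequences with the following properties.
\begin{enumerate}
\item It contains the constant sequences and is closed under termwise sums and products.
\item It contains the termwise inverse of each of its nowhere vanishing members.
\item It contains every solution of a recurrence
\[
u_{n+d}=c^{(0)}_nu_n+\dots+c^{(d-1)}_nu_{n+d-1}+c^{(d)}_n\qquad(n\ge0)
\]
whose coefficient sequences $c^{(0)},\dots,c^{(d)}$ it contains.
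\end{enumerate}
\end{definition}

Holonomic and $q$-holonomic sequences are nested, once finitely many terms are discarded. So are iterated sums and products with arbitrary non-vanishing denominators, as in Karr's theory of summation \cite{Karr}, and the convergents of a continued fraction with nested partial quotients, provided they are finite.

\begin{theorem}[Linear Gap Theorem]\label{t:nested}
Let $(u_n)_{n\ge0}$ be a nested sequence. There is an integer $m\ge1$ such that, on each residue class modulo $m$, exactly one of the following holds.
\begin{enumerate}
\item $h(u_n)\in\Omega(n)$. More precisely, for every $\eps>0$ there is $c>0$ such that $h(u_n)>cn$ outside a set of upper density at most $\eps$.
\item For large $n$, we have $u_n=R(n)$ with $R\in\Qbar(s)$ non-constant. Hence $h(u_n)=(\deg R)\log n+O(1)$.
\item The sequence is eventually constant.
\end{enumerate}
\end{theorem}

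Some comments are in order.
\begin{itemize}
\item No nested sequence has height of order $\log^2n$, $\sqrt n$, or $n/\log n$. The special case of holonomic sequences gives the gap between $\log n$ and $n$ in the problem of \cite{BNZ2}.
\item The bound $n$ is optimal, and $c$ cannot be chosen independently of the sequence. See Section~\ref{s:examples}.
\item The arguments of \cite{ABS,BNZ2} rely on analytic properties of the generating series. Such properties do not survive termwise division, and our proof makes no use of generating series.
\end{itemize}

\subsection{Heights along orbits of solvable maps}

Theorem~\ref{t:nested} follows from a dynamical statement. Let $X$ be an irreducible quasi-projective variety over $\Qbar$, let $\Phi$ be a birational self-map of $X$, and let $\sigma$ be the automorphism $f\mapsto f\circ\Phi$ of $\Qbar(X)$.

\begin{definition}\label{d:solvable}
Let $F\subseteq F'$ be $\sigma$-stable subfields of $\Qbar(X)$. An element $w\in F'$ is \emph{limited over $F$} if there is a finite-dimensional $F$-subspace $V\subseteq F'$ such that every $\sigma^nw$, $n\ge0$, is a quotient of two elements of $V$. The map $\Phi$ is \emph{solvable} if there is a chain of $\sigma$-stable fields
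\[
\Qbar=F_0\subseteq F_1\subseteq\dots\subseteq F_r=\Qbar(X)
\]
in which every element of $F_i$ is limited over $F_{i-1}$.
\end{definition}

The word ``limited'' is borrowed from Chatzidakis and Hrushovski \cite{CH}. The elements limited over $F$ form a field containing $F$, so it is enough to test generators. In geometric terms, $\Phi$ preserves a tower of rational fibrations, and at each stage its iterates have bounded degree along the fibres.

\begin{theorem}\label{t:dyn}
Let $\Phi$ be a solvable birational self-map of $X$. Let $x\in X(\Qbar)$ have a well-defined and Zariski dense forward orbit, and let $f\in\Qbar(X)$. Then one of the following holds.
\begin{enumerate}
\item For every $\eps>0$ there is $c>0$ such that $f(\Phi^n(x))$ is defined and has height greater than $cn$ for all $n$ outside a set of upper density at most $\eps$.
\item There is $R\in\Qbar(s)$ such that $f(\Phi^n(x))=R(n)$ for all large $n$.
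\end{enumerate}
\end{theorem}

We do not reach arbitrary rational maps, and we do not prove the expected gap between $n$ and $n\log n$ for holonomic sequences. Both questions are discussed in Section~\ref{s:comments}.

\subsection*{Outline}
Section~\ref{s:examples} gives examples and Section~\ref{s:prelim} collects the tools. Sections~\ref{s:linear}--\ref{s:apparent} treat the projective orbit of a linear system with coefficients in $\Qbar(n)$. If the system has a singularity that cannot be removed, we reconstruct a long transfer matrix from a single orbit of small height, and we show that its determinant has too many zeros. This step is inspired by the Chudnovskys' theorem on $G$-functions \cite{CC}. If all singularities can be removed, we use Skolem's $p$-adic interpolation, in a form close to \cite{BBY,Poo}. Auxiliary polynomials in the index $n$ have been used before in \cite{PZ,BNZ2}. Section~\ref{s:descent} reduces towers of any depth to such linear orbits and to orbits on abelian varieties. The main theorems are proved in Section~\ref{s:proof}, and Section~\ref{s:comments} draws some consequences.

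\subsection*{Notation}
We put $\bN=\{0,1,2,\dots\}$ and $k=\Qbar(s)$. For $\beta\in\Qbar$, the ring of elements of $k$ regular at $\beta$ is $\cO_\beta$. For a square matrix $B$ over $k$, we put
\[
B_m(s)=B(s+m-1)\cdots B(s+1)B(s).
\]
The projective height of a non-zero vector $y$ is $h[y]$, and the height of a tuple $\phi$ is $h(\phi)=h[1:\phi]$. The \emph{house} of an algebraic number is the largest modulus of its conjugates. An \emph{interval of length $T$} is a set of $T$ consecutive integers.

\section{Witnessing examples}\label{s:examples}

\subsection*{Linear growth}
The harmonic numbers $H_n=\sum_{j\le n}1/j$ have height of order $n$, because the denominator of $H_n$ divides $\operatorname{lcm}(1,\dots,n)$ and is divisible by every prime in $(n/2,n]$. On the other hand, $|H_n|_v\le n$ at every place $v$ of $\bQ$. So the growth in Theorem~\ref{t:nested} need not be visible at any fixed place. The sequence $2^{n/d}$ has height $(n\log2)/d$, which shows that $c$ depends on the sequence.

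\subsection*{Logarithmic growth}
Terms of linear height can cancel completely, as in
\[
H_1+\dots+H_n-(n+1)H_n=-n.
\]
By Theorem~\ref{t:nested}, every cancellation that leaves a sublinear height is of this kind.

\subsection*{Faster growth}
The sequences $n!$ and $2^{n^d}$ are nested, with heights of order $n\log n$ and $n^d$. Other nested sequences are $\sum_{j\le n}1/H_j$ and $\prod_{j\le n}(1+1/j!)$.

\subsection*{Solvable maps}
Triangular birational maps of affine space are solvable. So are fibrewise translations of abelian fibrations, and skew products over them that are linear in the new variables. The Somos-4 recurrence is of the last kind. By the classification in \cite{DF}, every birational self-map of a surface with dynamical degree $1$ is solvable.

\section{Preliminaries}\label{s:prelim}

\subsection{The lemmas of Siegel and Szemer\'edi}

\begin{lemma}\label{l:siegel}
For every number field $K$ there is a constant $c_K$ with the following property. Consider homogeneous linear equations over $K$ in $M$ unknowns, each of projective height at most $H$. If the solution space has dimension at least $\theta M>0$, then it contains a non-zero vector of integers of $K$ with houses at most $c_K(Me^H)^{1/\theta}$.
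\end{lemma}

\begin{proof}
The Bombieri--Vaaler form of Siegel's lemma \cite[\S2.9]{BG}, applied to a maximal independent set of equations, gives a solution with multiplicative projective height bounded as stated. By finiteness of the class number and the unit theorem, it can be scaled to have integral coordinates whose houses exceed this height by a bounded factor at most.
\end{proof}

\begin{lemma}\label{l:sz}
For $\eps>0$ and $t\ge1$ there is $S=S(\eps,t)$ with the following property. Let $J$ be a subset of an interval of length $T\ge S$, with $\#J\ge\eps T$. Then, for some positive integer $e\le S$, there are at least $T/S$ integers $j$ such that $j,j+e,\dots,j+(t-1)e\in J$.
\end{lemma}

\begin{proof}
By Szemer\'edi's theorem \cite{Sze}, there is $S_0$ such that a subset of density at least $\eps/2$ in an interval of length at least $S_0$ contains a progression of length $t$. Cut our interval into blocks with lengths in $[S_0,2S_0)$. The set $J$ has density at least $\eps/2$ in at least $\eps T/(4S_0)$ blocks. Choose a progression in each of them, and keep the most frequent common difference.
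\end{proof}

\subsection{Dense orbits}\label{ss:orbits}

From here to the end of Section~\ref{s:descent}, $\Phi$ is a birational self-map of $X$, and $x_n=\Phi^n(x)$ is a well-defined dense orbit. We put $\cF=\Qbar(X)$. Three facts will be used repeatedly.
\begin{enumerate}
\item[(O1)] If $f\in\cF$ is regular at $x_{n+m}$, then $\sigma^mf$ is regular at $x_n$, with the same value.
\item[(O2)] The points $x_n$, for $n$ in any infinite arithmetic progression, are dense in $X$.
\item[(O3)] The integers $n$ for which $x_n$ lies in a given proper closed subset of $X$ have density zero.
\end{enumerate}
The first is clear. For the second, irreducibility shows that one residue class modulo $e$ gives a dense set, and $\Phi$ carries density from each class to the next. The third follows from (O2) and the weak dynamical Mordell--Lang theorem for rational maps \cite{BHS}, which says that these $n$ form finitely many arithmetic progressions together with a set of density zero.

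A \emph{clock} is an element $s\in\cF$ with $\sigma s=s+1$ that is regular at every $x_n$ and satisfies $s(x_n)=n$.

\begin{lemma}\label{l:clock}
Either $\cF$ contains a clock, or the points $(n,x_n)$ are dense in $\bA^1\times X$.
\end{lemma}

\begin{proof}
Consider the polynomials $P\in\cF[Z]$ such that $P$ vanishes at $(n,x_n)$ whenever $x_n$ lies in some dense open set depending on $P$. They form a proper ideal, stable under $P(Z)\mapsto P^\sigma(Z+1)$. If this ideal is zero, the points are dense. Otherwise its monic generator $Z^d+aZ^{d-1}+\cdots$ is fixed, so $t=-a/d$ satisfies $\sigma t=t+1$. Since $t=\sigma^mt-m$ for all $m$, facts (O1) and (O2) show that $t$ is regular at every $x_n$. Then $t-t(x_0)$ is a clock.
\end{proof}

In the second case we replace $X$ by $\bA^1\times X$, with the map $(s,\xi)\mapsto(s+1,\Phi(\xi))$. This preserves solvability. \emph{We therefore assume that $\cF$ contains a clock $s$}, and we regard $k=\Qbar(s)$ as a subfield of $\cF$.

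\begin{lemma}\label{l:fields}
The field $k$ is algebraically closed in $\cF$. If $\tau=\sigma^e$ with $e\ge1$, and $k\subseteq E\subseteq\cF$ is a field with $\tau E\subseteq E$, then $\tau E=E$.
\end{lemma}

\begin{proof}
The algebraic closure of $k$ in $\cF$ is a finite extension of $k$ on which $\sigma$ acts. Its branch locus in $\bA^1$ is finite and invariant under $s\mapsto s+1$, hence empty. So the extension is trivial.

The fields $E$ and $\tau E$ have the same transcendence degree, hence the same algebraic closure $E'$ in $\cF$. Thus $\tau E'=E'$ and $[E':\tau E]=[E':E]<\infty$.
\end{proof}

\subsection{Large tuples}

\begin{definition}\label{d:large}
A sequence $(H_n)$ in $[0,\infty]$ is \emph{large} if for every $\eps>0$ there is $c>0$ such that
\[
\#\{\,n<N: H_n\le cN\,\}<\eps N\qquad\text{for all sufficiently large $N$.}
\]
A tuple $\phi$ of elements of $\cF$ is \emph{large} if the sequence $h(\phi(x_n))$ is large, undefined values being read as $\infty$.
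\end{definition}

Largeness is unaffected by shifts and by changes on a set of density zero. It can be tested separately on the residue classes modulo any integer.

\section{Linear orbits and a zero estimate}\label{s:linear}

This section and the next two are devoted to the following result.

\begin{theorem}\label{t:linear}
Let $D\ge2$, and let $v\in\cF^D$ have coordinates linearly independent over $k$. Suppose that $\sigma^ev=\lambda Bv$ for some $e\ge1$, $\lambda\in\cF^\times$, and $B\in\GL_D(k)$. Then the tuple $(v_2/v_1,\dots,v_D/v_1)$ is large.
\end{theorem}

We treat each residue class modulo $e$ separately, replacing $\Phi$, $x$, $s$ by $\Phi^e$, $x_r$, $(s-r)/e$ with $r$ large. So we may assume that $e=1$, and that $B$ and $B^{-1}$ are regular on $\bN$. We also normalize $v_1=1$. The vectors $\sigma^mv$ and $B_mv$ are proportional. By (O1), there is therefore a sequence of non-zero vectors $y_n\in\Qbar^D$ with
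\begin{equation}\label{e:rec}
y_{n+1}=B(n)y_n\qquad(n\in\bN),
\end{equation}
such that $y_n$ is proportional to $v(x_n)$ whenever the latter is defined. We must show that $h[y_n]$ is large. By (O2), every $Q\in\Qbar[s][Y_1,\dots,Y_D]$ that is homogeneous in $Y$ satisfies
\begin{equation}\label{e:generic}
Q(n,y_n)=0\text{ on an infinite arithmetic progression}\ \Longrightarrow\ Q(s,v)=0.
\end{equation}

We need a variant of Shidlovskii's lemma \cite{Shi} for recurrences. The use of Szemer\'edi's theorem for zeros of holonomic sequences goes back to B\'ezivin \cite{Bez89}. It will matter that $\eta$ below does not depend on $B$.

\begin{lemma}\label{l:zero}
For $\eps>0$ and $D\ge1$ there is $\eta=\eta(\eps,D)\in(0,1)$ with the following property. Let $(y_n)$ be any solution of a system \eqref{e:rec} of size $D$, with $B$ and $B^{-1}$ regular on $\bN$. Let $T$ be sufficiently large in terms of $B$ and $\eps$, and let $P\in\Qbar[s]^{1\times D}$ have degree at most $\eta T$. If $P(n)y_n=0$ for at least $\eps T$ integers $n$ in an interval of length $T$ contained in $\bN$, then $P(n)y_n=0$ on an infinite arithmetic progression.
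\end{lemma}

\begin{proof}
Let $S=S(\eps,D)$ and $\eta=1/(2DS)$. We may assume $P\ne0$. Lemma~\ref{l:sz} gives $e\le S$ and at least $T/S$ integers $j\ge0$ with $P(j+ie)y_{j+ie}=0$ for $0\le i<D$.

Put $P_i(s)=P(s+ie)B_{ie}(s)$, so that $P_i(n)y_n=P(n+ie)y_{n+ie}$. Let $W$ be the $k$-span of all the $P_i$, and let $t=\dim W$. The semilinear map $Q(s)\mapsto Q(s+e)B_e(s)$ sends $P_i$ to $P_{i+1}$. Hence it preserves $W$, and $P_0,\dots,P_{t-1}$ is a basis of $W$. A non-zero $t\times t$ minor of this basis has at most $D\eta T+O(1)<T/S$ zeros. So it is non-zero at one of our integers $j$.

For $n\in\bN$, let $W(n)$ be the space of values at $n$ of the elements of $W$ that are regular at $n$. It has dimension $t$, and $W(n+e)B_e(n)\subseteq W(n)$. The space $W(j)$ is spanned by $P_0(j),\dots,P_{t-1}(j)$, so it annihilates $y_j$. By induction, $W(j+ie)$ annihilates $y_{j+ie}$ for every $i\ge0$. As $P(n)\in W(n)$, the lemma follows.
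\end{proof}

Only the class of $B$ modulo scalars is relevant. We therefore introduce the matrix
\[
\Theta=B\otimes{}^t\!B^{-1}\in\SL_{D^2}(k),
\]
which represents conjugation by $B$. Given $\alpha\in\Qbar$, choose $i_0$ such that $\Theta$ is regular at $\alpha+i$ for all integers $i$ with $|i|\ge i_0$. We call the class $\alpha+\bZ$ a \emph{true singularity} if $\Theta_{2i_0}$ has a pole at $\alpha-i_0$. Since $\Theta$ is invertible wherever it is regular, this depends neither on $i_0$ nor on the representative $\alpha$. The notion is a projective version of the finite singularities of van Hoeij \cite{vH}. The proof of Theorem~\ref{t:linear} splits according to whether a true singularity exists.

\section{First case: systems with a true singularity}\label{s:true}

\begin{proposition}\label{p:true}
If there is a true singularity, then $h[y_n]$ is large.
\end{proposition}

Let $K$ be a number field over which $B$ and $y_0$ are defined. The main step is the following construction.

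\begin{lemma}\label{l:aux}
For every $\eps\in(0,1)$ there is $C>0$ with the following property. Let $N_0\in\bN$ and $T\ge C$ be integers, and suppose that $h[y_n]\le T$ for at least $\eps T$ integers $n\in[N_0,N_0+T)$. Then there are an integer $m\in[T/C,T]$ and a non-zero $\Delta\in K[s]$ of degree at most $DT$ such that:
\begin{enumerate}
\item the matrix $\Delta\Theta_m$ has polynomial entries;
\item for every integer $n\in[N_0,N_0+DT]$, the number $\Delta(n)$ is an algebraic integer of house at most $e^{CT}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J$ be the given set of integers. Let $q\in K[s]$ be the least common denominator of $B$ and $B^{-1}$, and let $\kappa\ge1$ bound the degrees of $qB$ and $qB^{-1}$. Put
\[
g=\lceil4/\eps\rceil,\qquad \eta=\eta(4/g^2,D^2),\qquad L=\lfloor\eta T/2\rfloor,\qquad m_0=\lfloor L/(2\kappa g)\rfloor .
\]
The $g$ sets $J-im_0$, $0\le i<g$, lie in an interval of length $2T$, and their cardinalities add up to at least $4T$. By inclusion--exclusion, two of them share at least $4T/g^2$ elements. Hence there is $m$ with $m_0\le m\le L/(2\kappa)$ such that $J'=J\cap(J-m)$ has at least $4T/g^2$ elements.

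We look for a polynomial matrix
\[
A(s)=\sum_{l=0}^LA^{(l)}\binom{s-N_0}{l},\qquad A^{(l)}\in K^{D\times D},
\]
such that
\begin{equation}\label{e:wedge}
A(n)y_n\wedge y_{n+m}=0\qquad\text{for all $n\in J'$.}
\end{equation}
These are linear equations in $D^2(L+1)$ unknowns, each of height at most $2T+T\log2$. Write $q_m(s)=q(s)q(s+1)\cdots q(s+m-1)$. Every matrix $\rho\,q_mB_m$, with $\rho\in K[s]$ of degree at most $L-\kappa m$, is a solution. So the solution space has dimension at least $(L+1)/2$. By Lemma~\ref{l:siegel}, there is a solution $A\ne0$ for which the entries of the $A^{(l)}$ are algebraic integers of house $e^{O(T)}$.

We claim that $A$ is a scalar multiple of $B_m$. The polynomial matrix $Z=q_mB_m^{-1}A$ has degree at most $2L\le\eta T$. By \eqref{e:wedge}, we have $Z(n)y_n\wedge y_n=0$ on $J'$. Apply Lemma~\ref{l:zero} to each coordinate of this expression, viewed as a linear form in $y_n\otimes y_n$. Together with \eqref{e:generic}, it gives $Zv\wedge v=0$. Thus $Zv=\zeta v$ with $\zeta\in\cF$. Being an eigenvalue of $Z$, the element $\zeta$ is algebraic over $k$, so $\zeta\in k$ by Lemma~\ref{l:fields}. The coordinates of $v$ are linearly independent over $k$, and therefore $Z=\zeta I$. This proves the claim.

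Now $\Delta=\det A$ is non-zero. The matrix $\Delta\Theta_m$ represents the map $Y\mapsto AY\operatorname{adj}(A)$, which gives (1). For $N_0\le n\le N_0+DT$, the numbers $\binom{n-N_0}{l}$ are integers between $0$ and $2^{DT}$, which gives (2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:true}]
Fix $\eps\in(0,1)$, and let $C$ be the constant of Lemma~\ref{l:aux} for $\eps/5$. Let $c>0$ be small. Suppose that, for some large $N$, at least $\eps N$ integers $n<N$ satisfy $h[y_n]\le cN$. Put $T=\lceil cN\rceil$. Some interval $[N_0,N_0+T)$ with $N_0\ge\eps N/2$ contains at least $\eps T/5$ of them. Let $m$ and $\Delta$ be given by the lemma.

Let $\alpha+\bZ$ be a true singularity, with $i_0$ as in its definition. For $i_0\le i\le m-i_0$, we have
\[
\Theta_m(s)=\Theta_{m-i-i_0}(s+i+i_0)\cdot\Theta_{2i_0}(s+i-i_0)\cdot\Theta_{i-i_0}(s).
\]
At $s=\alpha-i$, the outer factors are regular and invertible, while the middle factor has a pole. Hence $\Delta(\alpha-i)=0$. So we can write
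\[
\Delta(s)=\Delta^*(s)\prod_{i=i_0}^{m-i_0}(s-\alpha+i),
\]
where the product has $\mu\ge T/(2C)$ factors.

Let $d\le DT$ be the degree of $\Delta$ and $\ell$ its leading coefficient. The $d$th finite difference of $\Delta$ at $N_0$ is $d!\,\ell$, so this number is a non-zero algebraic integer. Embed $\Qbar$ in $\mathbb C$ so that $|d!\,\ell|\ge1$. The finite difference of order $d-\mu$ of $\Delta^*$ equals $(d-\mu)!\,\ell$. Hence some integer $n\in[N_0,N_0+d]$ satisfies
\[
|\Delta^*(n)|\ge2^{-d}(d-\mu)!\,|\ell|\ge2^{-d}d^{-\mu}.
\]
For large $N$, each factor $|n-\alpha+i|$ is at least $\eps N/3$. As $T\le2cN$, we obtain
\[
e^{CT}\ge|\Delta(n)|\ge2^{-DT}\Big(\frac{\eps N}{3DT}\Big)^{\mu}\ge2^{-DT}\Big(\frac{\eps}{6Dc}\Big)^{T/(2C)}.
\]
The constant $C$ does not depend on $c$. So this is false once $c$ is small enough.
\end{proof}

\section{Second case: systems without true singularities}\label{s:apparent}

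\begin{proposition}\label{p:apparent}
If there is no true singularity, then $h[y_n]$ is large.
\end{proposition}

We first remove the poles of $\Theta$, and then interpolate $p$-adically.

\begin{lemma}\label{l:gauge}
If there is no true singularity, there is $U\in\GL_{D^2}(k)$ such that
\[
\Xi(s)=U(s+1)^{-1}\Theta(s)U(s)\in\GL_{D^2}(\Qbar[s]).
\]
\end{lemma}

\begin{proof}
For $\beta\in\Qbar$, the lattice $\Lambda_\beta=\Theta(s-1)\Theta(s-2)\cdots\Theta(s-m)\,\cO_\beta^{D^2}$ is independent of $m$ for large $m$. It equals $\cO_\beta^{D^2}$ if $\Theta$ has no pole among $\beta-1,\beta-2,\dots$. As there is no true singularity, the same holds if $\Theta$ has no pole among $\beta,\beta+1,\dots$. These two cases cover all but finitely many $\beta$. So the $\Lambda_\beta$ are the localizations of a free $\Qbar[s]$-module of rank $D^2$. Let the columns of $U$ be a basis of it. The substitution $s\mapsto s+1$ carries $\Lambda_{\beta+1}$ onto $\Theta\Lambda_\beta$. Hence $\Xi\in\GL_{D^2}(\cO_\beta)$ for every $\beta$.
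\end{proof}

\begin{lemma}\label{l:interp}
Let $p$ be an odd prime and $t\ge2$ an integer. Let $\Xi\in\GL_l(\bZ_p[s])$, and let $z_n\in\bZ_p^l$ satisfy $z_{n+1}=\Xi(n)z_n$. There is a positive multiple $M$ of $p^{2t}$ such that, for every $r\in\bN$, the map $j\mapsto z_{r+Mj}$ extends to an analytic function bounded by $1$ on the disc $|j|_p\le p^{t-1}$ of $\mathbb C_p$.
\end{lemma}

\begin{proof}
Let $M=p^{2t}\cdot\#\GL_l(\bZ/p^t\bZ)$. Then $\Xi_M(r)\equiv I\pmod{p^t}$. By Taylor expansion, $\Xi_M(r+Mj)=I+p^tG(p^tj)$ for a polynomial matrix $G$ over $\bZ_p$. Write $z(j)=z_{r+Mj}$, and let $\delta$ be the forward difference operator. By induction,
\[
\delta^iz(j)=p^{ti}G^{(i)}(p^tj)\,z(j),
\]
where the polynomial matrices $G^{(i)}$ over $\bZ_p$ are defined by $G^{(0)}=I$ and
\[
p^tG^{(i+1)}(Y)=G^{(i)}(Y+p^t)\big(I+p^tG(Y)\big)-G^{(i)}(Y).
\]
On the given disc, the $i$th term of the series $\sum_i\delta^iz(0)\binom ji$ is thus bounded by $p^{-ti}\,p^{(t-1)i}\,p^{i/(p-1)}\le p^{-i/2}$. This series is the required extension.
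\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:apparent}]
Let $U$ and $\Xi$ be as in Lemma~\ref{l:gauge}, and let $q$ be the least common denominator of $U$. After shifting the origin, we may assume that $U$ and $U^{-1}$ are regular on $\bN$. Choose a non-zero solution of $y^*_{n+1}={}^t\!B(n)^{-1}y^*_n$, and put $z_n=U(n)^{-1}(y_n\otimes y_n^*)$. Then
\begin{equation}\label{e:z}
z_{n+1}=\Xi(n)z_n,\qquad q(n)\,y_n\otimes y_n^*=(qU)(n)\,z_n .
\end{equation}
Let $K$ be a number field of definition for these data. Choose an odd prime $p$ and an embedding $K\hookrightarrow\bQ_p$ for which $\Xi$, $\Xi^{-1}$, $qU$, and $z_0$ have coefficients in $\bZ_p$.

Fix $\eps\in(0,1)$ and put $\eta=\min\{\eta(\eps/4,D),\eps/6\}$. Let $t$ be an integer, to be chosen in terms of $\eta$, $p$, and $K$ alone. Let $M$ be given by Lemma~\ref{l:interp}, and put $c=1/M$.

Suppose that, for arbitrarily large $N$, at least $\eps N$ integers $n<N$ satisfy $h[y_n]\le cN$. Put $T=\lceil N/M\rceil$. For some $r\in[0,M)$, which we may take to be independent of $N$, at least $\eps T/2$ integers $j\in[0,T)$ satisfy $h[y_{r+Mj}]\le T$.

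Write $n=r+Mj$ and
\[
a(j)=q(n)\,y_{n,2}\,y^*_{n,i},\qquad b(j)=q(n)\,y_{n,1}\,y^*_{n,i}.
\]
By \eqref{e:generic}, the index $i$ can be chosen so that $b$ is not identically zero. By \eqref{e:z} and Lemma~\ref{l:interp}, the functions $a$ and $b$ are analytic and bounded by $1$ on the disc of radius $\varrho=p^{t-1}$. As $b$ has finitely many zeros in $\bZ_p$, there is $\beta>0$ such that the integers $j$ with $|b(j)|_p<\beta$ lie in finitely many residue classes of total density less than $\eps/4$. Discarding them leaves, for large $T$, a set $J\subseteq[0,T)$ with $\#J\ge\eps T/4$, on which $|b|_p\ge\beta$ and $\varphi=a/b$ has height at most $T$.

Let $L=\lfloor\eta T/2\rfloor$, so that $3L\le\#J$. By Lemma~\ref{l:siegel}, there are polynomials $Q_1$ and $Q_2$ of degree less than $2L$, not both zero, such that $Q_1\varphi=Q_2$ at $3L$ points of $J$. Their coefficients in the basis $\binom jl$ are integers of $K$ of house $e^{O(T)}$. For every $j\in J$, the number $\gamma_j=Q_1(j)\varphi(j)-Q_2(j)\in K$ therefore satisfies
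\[
h(\gamma_j)\le C_1T,
\]
where $C_1$ depends only on $K$.

On the disc of radius $\varrho$ we have $|\binom jl|_p\le(p\varrho)^l$. So the analytic function $Q_1a-Q_2b$ is bounded there by $(p\varrho)^{2L}$. It has $3L$ zeros in $\bZ_p$. By the $p$-adic Schwarz lemma, it is bounded on $\bZ_p$ by $(p\varrho)^{2L}\varrho^{-3L}=p^{(3-t)L}$. Hence
\[
|\gamma_j|_p\le\beta^{-1}p^{(3-t)L}\qquad(j\in J).
\]
If $\gamma_j\ne0$, Liouville's inequality gives $|\gamma_j|_p\ge\exp(-[K:\bQ]C_1T)$. We choose $t$ so that $(t-3)\,\eta\log p>4[K:\bQ]C_1$. For large $T$, it follows that $\gamma_j=0$ for every $j\in J$.

Thus $Q_1(j)\,y_{r+Mj,2}=Q_2(j)\,y_{r+Mj,1}$ on $J$. We apply Lemma~\ref{l:zero} to the sequence $(y_{r+Mj})_j$, whose matrix is $B_M(r+Ms)$. The identity then holds on an infinite arithmetic progression. By \eqref{e:generic}, the elements $v_1$ and $v_2$ are linearly dependent over $k$, a contradiction.
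\end{proof}

Propositions~\ref{p:true} and~\ref{p:apparent} prove Theorem~\ref{t:linear}.

\section{Descent in a solvable tower}\label{s:descent}

Solvability enters the proof only in this section.

\begin{theorem}\label{t:subfield}
Suppose that $\Phi$ is solvable. Let $\tau=\sigma^e$ with $e\ge1$, and let $E$ be a $\tau$-stable field with $k\subsetneq E\subseteq\cF$. Then $E$ contains a large tuple.
\end{theorem}

By Lemma~\ref{l:fields}, $\tau$ is an automorphism of $E$. The difficulty is that $E$ may meet the lower stages of the tower only in $k$. The next lemma overcomes this. It is an elementary form of the model-theoretic principle that non-orthogonality to the fixed field produces an internal quotient; compare \cite{CH}.

\begin{lemma}\label{l:descent}
Under the hypotheses of Theorem~\ref{t:subfield}, there are $u\in E\setminus k$ and a finite-dimensional $k$-subspace $U\subseteq E$ such that every $\tau^nu$, $n\ge0$, is a quotient of two elements of $U$.
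\end{lemma}

\begin{proof}
Adjoining $s$ to the fields of Definition~\ref{d:solvable}, we get a chain $k=F_0\subseteq\dots\subseteq F_r=\cF$ with the same property. Over $k$, the field $E$ is linearly disjoint from $F_0$ but not from $F_r$. Choose $i$ such that it is linearly disjoint from $F=F_{i-1}$ but not from $F_i$. Take a shortest family $w_0,\dots,w_t\in F_i$ that is linearly independent over $k$ and dependent over $E$. Then
\[
w_0=u_1w_1+\dots+u_tw_t,\qquad u_j\in E,
\]
where $w_1,\dots,w_t$ are linearly independent over $E$ and some $u_j$ is not in $k$.

Apply $\tau^n$ and clear denominators. Since the $w_j$ are limited over $F$, we obtain relations
\begin{equation}\label{e:descent}
w_{n,0}=\tau^n(u_1)\,w_{n,1}+\dots+\tau^n(u_t)\,w_{n,t},
\end{equation}
in which all the $w_{n,j}$ belong to a single finite-dimensional $F$-space $V$. As $\tau E=E$, the elements $w_{n,1},\dots,w_{n,t}$ are linearly independent over $E$.

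Let $(\beta_a)$ be a basis of the span of $V$ over the compositum $EF$. Divide the $\beta_a$ by a common denominator of the coordinates of an $F$-basis of $V$. Then $V\subseteq\sum_aU_0F\beta_a$ for some finite-dimensional $k$-subspace $U_0\subseteq E$. Let $(f_b)$ be a $k$-basis of $F$. By linear disjointness, the products $f_b\beta_a$ are linearly independent over $E$. Every $w_{n,j}$ is a combination of them with coefficients in $U_0$.

Comparing coefficients in \eqref{e:descent} gives a linear system of rank $t$ for $\tau^nu_1,\dots,\tau^nu_t$, with entries in $U_0$. By Cramer's rule, each $\tau^nu_j$ is a quotient of two $t\times t$ determinants with entries in $U_0$. We take for $U$ the span of the products of $t$ elements of $U_0$.
\end{proof}

Let $Y$ be a smooth projective variety over $k$ with function field $E$. It is geometrically irreducible by Lemma~\ref{l:fields}. We distinguish two cases according to its irregularity. The first lemma below takes the place of Weil's regularization theorem.

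\begin{lemma}\label{l:regular}
If $H^1(Y,\cO_Y)=0$, then there is a $k$-subspace $W\subseteq E$ of finite dimension at least $2$ such that $\tau^lW=\lambda W$ for some $l\ge1$ and $\lambda\in E^\times$.
\end{lemma}

\begin{proof}
In this proof, a \emph{space} is a non-zero finite-dimensional $k$-subspace $W$ of $E$. For a valuation $\nu$ of $E$ trivial on $k$, put $\nu(W)=\min_{w\in W}\nu(w)$. Put $\Div(W)=-\sum_P\nu_P(W)P$, where $P$ runs over the prime divisors of $Y$, so that $W\subseteq H^0(Y,\Div(W))$. Let $\deg W$ be the degree of $\Div(W)$ with respect to a fixed ample class. It is non-decreasing in $W$ and invariant under scaling by $E^\times$.

Let $u$ and $U$ be as in Lemma~\ref{l:descent}, and put $d=\deg U$. As $H^1(Y,\cO_Y)=0$, the effective divisors of degree at most $d$ fall into finitely many linear equivalence classes. Fix a representative of each class. Every space of degree at most $d$ can be scaled so that $\Div(W)$ is one of these representatives, and we then call it \emph{normalized}.

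Say that $W$ is \emph{$T$-bounded} if $\deg\tau^iW\le d$ for $0\le i\le T$. The space $k+ku$ is $T$-bounded for every $T$. The largest dimension of a $T$-bounded space is finite and non-increasing in $T$. So it equals some $D\ge2$ for all $T\ge T_0$, say.

Each $\tau^i$ induces an isomorphism between two dense open subschemes of $Y$. Hence the valuations $\nu_P\circ\tau^i$, for $0\le i\le T_0$, are attached to prime divisors of $Y$, apart from finitely many exceptions $\nu_1,\dots,\nu_g$. Each $\nu_j$ takes finitely many values on a finite-dimensional $k$-space. So the tuple
\[
\big(\Div(W),\nu_1(W),\dots,\nu_g(W)\big)
\]
takes finitely many values on normalized spaces. If $W$ and $W'$ have the same tuple, then $\Div(\tau^i(W+W'))=\Div(\tau^iW)$ for $0\le i\le T_0$. If moreover both are $T_0$-bounded of dimension $D$, then $W+W'$ is $T_0$-bounded, and so $W=W'$.

Up to scaling, there are therefore only finitely many $T_0$-bounded spaces of dimension $D$, say $M$. Take a $(T_0+M)$-bounded space $W$ of dimension $D$. Two of the spaces $W,\tau W,\dots,\tau^MW$ are proportional, and the lemma follows.
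\end{proof}

\begin{lemma}\label{l:irregular}
If $H^1(Y,\cO_Y)\ne0$, then $E$ contains a large tuple.
\end{lemma}

\begin{proof}
Let $Y\to P$ be the Albanese map, where $P$ is a torsor under a non-zero abelian variety $A$ over $k$. These are birational invariants of $Y$, so $\tau$ gives isomorphisms of $P$ and $A$ with their twists by $s\mapsto s+e$. The set of points of $\bA^1$ at which $A$ has bad reduction is finite and invariant under this translation, hence empty. An abelian scheme over $\bA^1$ in characteristic zero is constant, because $\bA^1$ is simply connected and the period map is constant by Liouville's theorem. Thus $A$ comes from an abelian variety $A_0$ over $\Qbar$.

If $\nu$ is the order of the torsor $P$, then $P/A[\nu]$ is isomorphic to $A$. Every automorphism of the $k$-variety $A$ is defined over $\Qbar$, since this holds for group automorphisms and $A_0(k)=A_0(\Qbar)$. We obtain a non-constant point $\pi\in A_0(E)$ and an automorphism $\psi$ of the variety $A_0$ such that $\tau\pi=\psi(\pi)$.

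Regard $\pi$ as a rational map $X\dashrightarrow A_0$, and fix $r\in\bN$. There is $z\in A_0(\Qbar)$ with $\pi(x_{r+en})=\psi^n(z)$ whenever the left side is defined. The orbit of $z$ is infinite by (O2). It lies in $A_0(K)$ for a number field $K$ over which $\psi$ is defined. By the Mordell--Weil theorem, it gives an infinite orbit $(\bar z_n)$ of an affine automorphism of the lattice $A_0(K)/\mathrm{torsion}$.

Write $(\bar z_n,1)=\Gamma^n(\bar z_0,1)$, where $\Gamma$ is an injective endomorphism of the lattice spanned by these vectors. The vector $(\bar z_0,1)$ is cyclic, so $1+\|\bar z_n\|\gg\|\Gamma^n\|$. As $\Gamma$ has infinite order, Kronecker's theorem shows that it has an eigenvalue of modulus greater than $1$, or a non-trivial Jordan block at a root of unity. In both cases $\|\Gamma^n\|\gg n$. So the N\'eron--Tate height of $\psi^n(z)$ is $\gg n^2$ for large $n$. The affine coordinates of $\pi$ in a projective embedding of $A_0$ thus form a large tuple.
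\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:subfield}]
If $H^1(Y,\cO_Y)\ne0$, apply Lemma~\ref{l:irregular}. Otherwise, let $v$ be a basis of the space $W$ of Lemma~\ref{l:regular}. Then $\sigma^{el}v=\lambda Bv$ with $B\in\GL_D(k)$, and Theorem~\ref{t:linear} applies.
\end{proof}

\section{Proof of the main theorems}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{t:dyn}]
As explained in Section~\ref{ss:orbits}, we may assume that $\cF$ contains a clock. If $f\in k$, then (2) holds. Suppose that $f\notin k$. By (O3), it suffices to show that $f$ is large.

Let $t\ge1$ be the transcendence degree of $\cF$ over $k$. For $e\ge1$, the field
\[
E_e=k(f,\sigma^ef,\sigma^{2e}f,\dots)
\]
contains a large tuple $\phi_e$, by Theorem~\ref{t:subfield}. As soon as one of the displayed generators is algebraic over $k$ and its predecessors, so are all later ones. Hence $E_e$ is algebraic over $k(f,\sigma^ef,\dots,\sigma^{(t-1)e}f)$. Each coordinate of $\phi_e$ is thus a root of a non-zero polynomial over $\Qbar[s,f,\dots,\sigma^{(t-1)e}f]$. By (O3), its leading coefficient is non-zero at $x_n$ for all $n$ outside a set of density zero. So there is a constant $C_e$ such that
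\begin{equation}\label{e:transfer}
h(\phi_e(x_n))\le C_e\Big(\log(n+2)+\sum_{i=0}^{t-1}h\big(f(x_{n+ie})\big)\Big)
\end{equation}
outside a set of density zero.

Fix $\eps>0$ and let $S=S(\eps,t)$. Suppose that $N$ is large and that at least $\eps N$ integers $n<N$ satisfy $h(f(x_n))\le cN$. By Lemma~\ref{l:sz} and \eqref{e:transfer}, there is $e\le S$ such that
\[
h(\phi_e(x_n))\le C_e(t+1)\,cN
\]
for at least $N/(2S)$ integers $n<N$. The finitely many tuples $\phi_e$, $e\le S$, are large. So this is impossible if $c$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:nested}]
By induction on the construction of a nested sequence, we can write $u_n=f(x_n)$, where $x_{n+1}=\Psi(x_n)$ and $\Psi$ is a rational self-map of an affine space of the following shape. The coordinates are divided into blocks. Each block is transformed by an affine map whose coefficients are rational functions of the earlier blocks. These coefficients, and the function $f$, are regular at every $x_n$. Indeed, a recurrence of order $d$ adds one block, consisting of $d$ consecutive terms of its solution.

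Let $X_{r,m}$ be the Zariski closure of $\{x_{r+mn}:n\ge0\}$, and choose $r\ge0$ and $m\ge1$ so that it is minimal. Then $X_{r+m,m}=X_{r,m}$, so $\Psi^m$ maps $X_{r,m}$ dominantly to itself and permutes its irreducible components. Some power of $\Psi^m$ preserves a component containing $x_r$. By minimality, $X_{r,m}$ is irreducible. Taking images under $\Psi^j$, we see that every $X=X_{r+j,m}$ is irreducible, and that $\Psi^m$ induces a dominant rational self-map $\Phi$ of $X$.

Let $F_i\subseteq\Qbar(X)$ be generated by the first $i$ blocks. Let $V_i$ be the $F_{i-1}$-span of $1$ and the coordinates of the $i$th block. Then $\Phi^*V_i\subseteq V_i$. If $\Phi^*$ is an automorphism of $F_{i-1}$, comparing dimensions gives $\Phi^*V_i=V_i$, so $\Phi^*$ is an automorphism of $F_i$. Hence $\Phi$ is birational, and the spaces $V_i$ show that it is solvable. Theorem~\ref{t:dyn} now applies on each residue class modulo $m$.
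\end{proof}

\section{Consequences and comments}\label{s:comments}

\subsection{Sequences of intermediate growth}

Because Theorem~\ref{t:nested} controls most indices, it has the following consequence.

\begin{corollary}\label{c:agree}
Let $(w_n)$ be any sequence of algebraic numbers with $h(w_n)\in o(n)$. If it agrees with a nested sequence on a set of positive upper density, then it agrees with a rational function of $n$ on a set of positive upper density.
\end{corollary}

\begin{proof}
On a residue class of type (1) in Theorem~\ref{t:nested}, the two sequences agree on a set of upper density at most $\eps$, for every $\eps>0$.
\end{proof}

For instance, the number of partitions of $n$ has height of order $\sqrt n$. The number of partitions of $n$ into powers of $2$ has height of order $\log^2n$ \cite{Mah}. Neither agrees with a nested sequence on a set of positive upper density. The second example belongs to a general statement about the four lower classes of \cite{ABS}.

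\begin{corollary}
A Mahler function whose coefficients form a nested sequence of height $o(n)$ is rational.
\end{corollary}

\begin{proof}
By Theorem~\ref{t:nested}, the coefficients are eventually rational in $n$ on residue classes, so the series is $D$-finite. A $D$-finite Mahler function is rational, by a theorem of B\'ezivin \cite{Bez94}.
\end{proof}

\subsection{What remains open}

We do not know whether Theorem~\ref{t:dyn} holds for every rational self-map. Our method needs transfer matrices whose degree grows only linearly with the number of steps, so that a number of orbit points proportional to $T$ determines $B_m$ for $m$ proportional to $T$. It says nothing, for example, about general solutions of discrete Painlev\'e equations, whose heights are the subject of Halburd's integrability test \cite{Hal}.

We also do not know whether the exceptional set in Theorem~\ref{t:nested} can be taken finite. This would imply the Skolem--Mahler--Lech theorem for all holonomic sequences, which is open; see \cite{BBY}.

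Finally, the classification asked for in \cite{BNZ2} still requires a gap between $n$ and $n\log n$. As pointed out there, this is close to an old open problem on Siegel's $E$-functions.

\begin{thebibliography}{KKL+25}

\bibitem[ABS23]{ABS} B. Adamczewski, J. Bell, and D. Smertnig, \emph{A height gap theorem for coefficients of Mahler functions}, J. Eur. Math. Soc. 25 (2023), 2525--2571.

\bibitem[BBY12]{BBY} J. P. Bell, S. N. Burris, and K. Yeats, \emph{On the set of zero coefficients of a function satisfying a linear differential equation}, Math. Proc. Cambridge Philos. Soc. 153 (2012).

\bibitem[BGS21]{BGS} J. P. Bell, D. Ghioca, and M. Satriano, \emph{Dynamical uniform bounds for fibers and a gap conjecture}, Int. Math. Res. Not. (2021).

\bibitem[BHS20]{BHS} J. P. Bell, F. Hu, and M. Satriano, \emph{Height gap conjectures, $D$-finiteness, and a weak dynamical Mordell--Lang conjecture}, Math. Ann. 378 (2020).

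\bibitem[BNZ20]{BNZ1} J. P. Bell, K. D. Nguyen, and U. Zannier, \emph{D-finiteness, rationality, and height}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem[BNZ23]{BNZ2} J. P. Bell, K. D. Nguyen, and U. Zannier, \emph{D-finiteness, rationality, and height II: lower bounds over a set of positive density}, Adv. Math. 414 (2023).

\bibitem[B\'ez89]{Bez89} J.-P. B\'ezivin, \emph{Une g\'en\'eralisation du th\'eor\`eme de Skolem--Mahler--Lech}, Quart. J. Math. Oxford 40 (1989).

\bibitem[B\'ez94]{Bez94} J.-P. B\'ezivin, \emph{Sur une classe d'\'equations fonctionnelles non lin\'eaires}, Funkcial. Ekvac. 37 (1994).

\bibitem[BG06]{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine Geometry}, Cambridge University Press, 2006.

\bibitem[CH08]{CH} Z. Chatzidakis and E. Hrushovski, \emph{Difference fields and descent in algebraic dynamics, I and II}, J. Inst. Math. Jussieu 7 (2008).

\bibitem[CC85]{CC} D. V. Chudnovsky and G. V. Chudnovsky, \emph{Applications of Pad\'e approximations to Diophantine inequalities in values of $G$-functions}, Lecture Notes in Math. 1135, Springer, 1985.

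\bibitem[DF01]{DF} J. Diller and C. Favre, \emph{Dynamics of bimeromorphic maps of surfaces}, Amer. J. Math. 123 (2001).

\bibitem[Dim19]{Dim} V. Dimitrov, \emph{A proof of the Schinzel--Zassenhaus conjecture on polynomials}, arXiv:1912.12545.

\bibitem[Hal05]{Hal} R. G. Halburd, \emph{Diophantine integrability}, J. Phys. A 38 (2005).

\bibitem[vH99]{vH} M. van Hoeij, \emph{Finite singularities and hypergeometric solutions of linear recurrence equations}, J. Pure Appl. Algebra 139 (1999).

\bibitem[Kar81]{Karr} M. Karr, \emph{Summation in finite terms}, J. ACM 28 (1981).

\bibitem[KKL+25]{KKL} G. Kenison, J. Konieczny, F. Luca, A. Scoones, M. Shirmohammadi, and J. Worrell, \emph{On the growth of hypergeometric sequences}, arXiv:2507.22437.

\bibitem[Mah40]{Mah} K. Mahler, \emph{On a special functional equation}, J. London Math. Soc. 15 (1940).

\bibitem[PZ84]{PZ} A. Perelli and U. Zannier, \emph{On recurrent mod $p$ sequences}, J. Reine Angew. Math. 348 (1984).

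\bibitem[Poo14]{Poo} B. Poonen, \emph{$p$-adic interpolation of iterates}, Bull. Lond. Math. Soc. 46 (2014).

\bibitem[Shi89]{Shi} A. B. Shidlovskii, \emph{Transcendental Numbers}, de Gruyter, 1989.

\bibitem[Sze75]{Sze} E. Szemer\'edi, \emph{On sets of integers containing no $k$ elements in arithmetic progression}, Acta Arith. 27 (1975).

\end{thebibliography}

\end{document}
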